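\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\newtheorem{example}[thm]{Example}

\newcommand{\pr}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\sX}{\mathcal{X}}

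\title[Fano varieties of large index]{Fano manifolds and simple normal crossing
Fano varieties of large index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be an $n$-dimensional complex Fano manifold with $-K_X\sim rH$ and $|H|$
base point free. We prove that $X$ is a weighted complete intersection if
$r\geq 15n/16+1$. We obtain the same classification for log Fano manifolds and for
simple normal crossing Fano varieties. Thus, when the fundamental system is free,
the classification by index extends from coindex three to a range of coindices
which grows linearly with the dimension.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be an $n$-dimensional Fano manifold of index $r$, so that $-K_X\sim rH$
with $r$ maximal. The number $c:=n+1-r$ is called the \emph{coindex}.
Kobayashi and Ochiai \cite{KO} showed that $c\leq 1$ only for projective spaces
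and hyperquadrics. The case $c=2$ was classified by T.~Fujita \cite{TF}, and the
case $c=3$ by Iskovskikh, Mori, Mukai, Wi\'sniewski and Mella
(see \cite{Muk,Mel}). K.~Fujita \cite{F} classified log Fano manifolds in the same
range $r\geq n-2$. These are the components of simple normal crossing (snc) Fano
varieties, which Koll\'ar \cite{Kol11} had used to construct terminal
singularities of unbounded embedding dimension.

The classical method cuts $X$ down to a curve or a K3 surface. For $c\geq 4$ it
leads to Calabi--Yau manifolds of dimension $c-1$, and we know of no
classification in the literature for any such $c$. On the other hand, in large
dimension the known lists contain only weighted complete intersections. One
expects this whenever the index is large compared with the dimension. For very
ample $H$ this is a relative of Hartshorne's conjecture \cite{Har}. It has been
studied by Ionescu and Russo \cite{IR,IR2}, who proved Hartshorne's conjecture for
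manifolds defined by quadrics.

We confirm the expectation in a linear range, provided that $|H|$ has no base
points. There is no assumption on the degree or on the equations of $X$, and $H$
need not be very ample.

\begin{thm}[= Main Theorem \ref{main}]\label{intro1}
Let $X$ be an $n$-dimensional Fano manifold with $-K_X\sim rH$ and $|H|$ base
point free. If $r\geq 15n/16+1$, then $(X,H)$ is a weighted complete intersection.
\end{thm}

\begin{thm}[= Theorems \ref{logthm} and \ref{sncthm}]
Assume that $r\geq 15n/16+1$.
\begin{enumerate}
\item If $(X,D)$ is an $n$-dimensional log Fano manifold with $-(K_X+D)\sim rL$
and $|L|$ base point free, then $(X,L)$ is a weighted complete intersection and
the components of $D$ are hypersurface sections.
\item If $\sX$ is an $n$-dimensional snc Fano variety with $k+1\geq 2$ components,
$\omega_{\sX}^\vee\simeq L^{\otimes r}$ and $L$ globally generated, then $\sX$ is
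a weighted complete intersection of the form
$(s_0s_1\cdots s_k=G_1=\dots=G_e=0)$, where the $s_j$ are coordinates.
\end{enumerate}
\end{thm}

The constant $15/16$ is probably not optimal, but it cannot be replaced by $1/2$
(Example \ref{grass}). We have not been able to remove the hypothesis on base
points. Corollary \ref{sop} replaces it by a bound on the degrees of a system of
parameters. For lists of smooth Fano weighted complete intersections, see
\cite{PS,Ov}.

The idea of the proof is as follows. The system $|H|$ gives a finite morphism
$X\to\pr^n$. The lines through a general point of $X$ then form a smooth
subvariety of $\pr^{n-1}$ of codimension $c$. We show that the Chern roots of its
normal bundle are integers. Together with a Barth type theorem for $X$ and Nakano
vanishing, this determines the number of first order deformations of each very
negative weight of the cone over $X$. We use these deformations to enlarge the
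tangent bundle of the cone, one weight at a time. At each step we prove that the
most positive part of the enlarged bundle on a line comes from global sections.
At the end the bundle splits, and this forces the cone to be a complete
intersection.

Several ingredients are modelled on earlier work. Transporting sections along
chains of lines is a standard device for uniform bundles; see \cite{OSS} and
\cite{AW}. Chains of two lines on Fano manifolds of large index were studied in
\cite{HK}. Integrality conditions on Chern roots go back to Schwarzenberger (see
\cite{OSS}). The relation between Hodge--Riemann relations and total positivity
appears in \cite{MMS}, and Lemma \ref{sector} is a geometric form of a theorem of
Schoenberg \cite{Sch}. A Barth type theorem for coverings of $\pr^n$ of small
degree is due to Lazarsfeld \cite{Laz}. It does not apply here, since the degree
can be exponential in $n$.

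Section \ref{prelim} collects the preliminary results, and Section \ref{exsec}
gives examples. In Section \ref{thmsec} we state the Main Theorem and deduce the
other classification results from it. Its proof occupies Section \ref{proofsec}.

\medskip
\noindent\textbf{Notation and terminology.}
We work over $\C$. Following \cite{F}, a \emph{log Fano manifold} is a smooth
projective variety $X$ with a reduced snc divisor $D$ such that $-(K_X+D)$ is
ample. An \emph{snc Fano variety} is a connected projective snc variety $\sX$ with
$\omega_\sX^\vee$ ample. Projective bundles parametrize quotients. For a polarized
variety $(X,H)$ we write $\sO(j):=\sO_X(jH)$,
$\Gamma_*(\mathcal F):=\bigoplus_jH^0(X,\mathcal F(j))$ and
$R(X):=\Gamma_*(\sO_X)$. A \emph{split bundle} is a direct sum of sheaves $\sO(j)$.
We omit pullbacks from the notation when no confusion can arise.

\section{Preliminaries}\label{prelim}

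\subsection{Weighted complete intersections}

\begin{definition}
A polarized variety $(X,H)$ is a \emph{weighted complete intersection} if $R(X)$
is the quotient of a positively graded polynomial ring by a homogeneous regular
sequence.
\end{definition}

Let $X$ be smooth of dimension $n$. Put $R:=R(X)$ and $\hat X:=\Spec R$, and let
$\hat X^\times$ be the complement of the vertex. The tangent bundle of
$\hat X^\times$ descends to a bundle $\sE$ on $X$, with an exact sequence
\[
0\to\sO\to\sE\to T_X\to 0.
\]
The space $H^0(X,\bigwedge^p\sE^\vee(j))$ consists of the $p$-forms of weight $j$
on $\hat X^\times$. Such a form satisfies $j\omega=d\iota\omega+\iota d\omega$,
where $\iota$ is contraction with the Euler vector field.

\begin{proposition}\label{criterion}
Let $X$ be smooth with $H^1(\sO(j))=H^2(\sO(j))=0$ for all $j$. Assume that there
is an exact sequence
\[
0\to F=\bigoplus_{j=1}^e\sO(-d_j)\to P=\bigoplus_{i=0}^{n+e}\sO(-w_i)\to\sE^\vee\to 0
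\]
with all $d_j,w_i>0$. Then $(X,H)$ is a weighted complete intersection.
\end{proposition}

\begin{proof}
This sequence and the sequence
$0\to S^2F\to F\otimes P\to\bigwedge^2P\to\bigwedge^2\sE^\vee\to 0$
remain exact after applying $\Gamma_*$. Let $\omega_i\in\Gamma_*(\sE^\vee)$ be the
images of the basis of $\Gamma_*(P)$, and put $y_i:=\iota\omega_i\in R_{w_i}$.
Each $d\omega_i$ is an $R$-linear combination of the $\omega_a\wedge\omega_b$.
Hence $dy_i-w_i\omega_i\in R_+\Gamma_*(\sE^\vee)$. After an automorphism of $P$ we
may assume that $\omega_i=dy_i$. For homogeneous $f\in R_+$, write
$df=\sum a_idy_i$ and apply $\iota$. We get $f\in(y_0,\dots,y_{n+e})$. Therefore
$R=S/I$, where $S$ is the polynomial ring on the $y_i$, and
$\Gamma_*(P)=\Omega_S\otimes_SR$.

Lift the basis of $\Gamma_*(F)$ to homogeneous forms $\eta_j\in\Omega_S$, and put
$G_j:=\iota\eta_j\in I$. The form $d\eta_j$ vanishes on $\hat X^\times$, so its
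class in $\Gamma_*(\bigwedge^2P)$ lies in $\sum_a\eta_a\wedge\Gamma_*(P)$. Hence
$dG_j-d_j\eta_j\in R_+\Gamma_*(F)$, and the $dG_j$ generate $\Gamma_*(F)$.

Let $G\in I$ be homogeneous. Then $dG\in\Gamma_*(F)$, so there are homogeneous
$a_j\in S$ such that all partial derivatives of $G-\sum a_jG_j$ lie in $I$.
By Euler's formula $G-\sum a_jG_j\in S_+I$. Thus $I=(G_1,\dots,G_e)$ by Nakayama's
lemma, and $I$ has height $e$.
\end{proof}

\subsection{Chern roots of globally generated bundles}

In this subsection $M$ is a smooth connected projective variety of dimension
$N\geq c$, and $\psi=c_1(\sO_M(1))$ is an ample class. A bundle of rank $c$ on $M$
\emph{has roots} $\beta_1,\dots,\beta_c\in\C$ if its total Chern class is
$\prod(1+\beta_i\psi)$. We denote by $h_j$ and $s_\lambda$ the complete symmetric
polynomials and the Schur polynomials; see \cite[I.3]{Mac} for the identities used
below.

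\begin{lemma}\label{sector}
Assume that $H^{2j}(M,\Q)=\Q\psi^j$ for $j\leq c$. Then every nonzero root $\beta$
of a globally generated bundle $B$ of rank $c$ satisfies $|\arg\beta|\leq\pi c/N$.
\end{lemma}

\begin{proof}
For a rational number $\varepsilon>0$, the class
$\xi:=c_1(\sO_{\pr(B)}(1))+\varepsilon\psi$ is ample on $\pr(B)$. Put
$\gamma_i:=\beta_i+\varepsilon$. The pushforward of $\xi^{c-1+j}$ to $M$ is
$h_j(\gamma)\psi^j$.

Let $1\leq k\leq c$. The classes $\psi^i\xi^{k-1-i}$ $(0\leq i<k)$ form a basis of
$H^{2k-2}(\pr(B),\R)$. Let $\Omega$ be a product of $N+c+1-2k$ ample classes.
By the mixed Hodge--Riemann relations \cite{DN}, the form $\int\alpha\alpha'\Omega$
on this space has an orthogonal Lefschetz decomposition with sign $(-1)^j$ on the
part coming from primitive $(j,j)$-classes. Each part has dimension one, so the
determinant has sign $(-1)^{k(k-1)/2}$.

For $1\leq a\leq N-c+1$, let $\Omega$ tend to $\psi^{N-a-k+1}\xi^{c-k+a}$. The
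matrix of the form tends to a positive multiple of
$(h_{a+k-1-i-j}(\gamma))_{0\leq i,j<k}$. Reversing the rows and using the
Jacobi--Trudi formula, we get $s_{(a^k)}(\gamma)\geq 0$. These numbers are nonzero
polynomials in $\varepsilon$. Excluding finitely many $\varepsilon$, we may assume
that they are all positive.

Consider the matrix of hook Schur polynomials $(s_{(i|j)}(\gamma))$, where
$0\leq i\leq N-c$ and $0\leq j<c$. By Giambelli's formula, its minors are the
$s_\lambda(\gamma)$ with $\lambda\subset((N-c+1)^c)$. The rectangles correspond to
the minors with consecutive rows and columns which involve the first row or the
first column. If these minors of a real matrix are positive, then all minors are
positive \cite[Theorem 4.1]{GP}. So all these $s_\lambda(\gamma)$ are positive.

Let $\mathcal S\subset\R^{N+1}$ be the $c$-dimensional space of sequences
$(u_0,\dots,u_N)$ satisfying the linear recursion with characteristic polynomial
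$\prod(T-\gamma_i)$. By the bialternant formula, the above $s_\lambda(\gamma)$ are
the Pl\"ucker coordinates of $\mathcal S$. Hence any $c+1$ coordinates satisfy on
$\mathcal S$ a linear relation with strictly alternating signs. So no member of
$\mathcal S$ changes sign $c$ times. If $|\arg\gamma_i|>\pi c/N$, then
$u_j=\operatorname{Re}(z\gamma_i^j)$ changes sign at least $c$ times for general
$z\in\C$. Thus $|\arg\gamma_i|\leq\pi c/N$, and we let $\varepsilon\to0$.
\end{proof}

\begin{proposition}\label{integral}
Let $M\subset\pr^{N+c}$ with $N\geq 15c-1$. Let $B$ be a bundle of rank $c\geq1$
on $M$ such that $B$ and $B^\vee(2c-1)$ are globally generated. Then $B$ has roots,
and they are integers between $0$ and $2c-1$.
\end{proposition}

\begin{proof}
By Larsen's theorem \cite{Lar}, $\pi_i(\pr^{N+c},M)=0$ for $i\leq N-c+1$, and so
for $i\leq 14c$. In particular $B$ has roots and Lemma \ref{sector} applies to both
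bundles. Writing a root as $\beta=s+t\sqrt{-1}$, we get
\[
0\leq s\leq 2c-1,\qquad e^{\pi|t|}\leq e^{\pi s\tan(\pi/14)}\leq 3^s.
\]
Let $6c-2\leq k\leq 7c-3$. The reflection formula and the beta integral give
\[
\left|\binom{\beta}{k}\right|
=\left|\frac{\sin\pi\beta}{\pi}\int_0^1u^\beta(1-u)^{k-\beta-1}du\right|
\leq\int_0^1(3u)^s(1-u)^{k-s-1}du.
\]
The right hand side is convex in $s$, and equals $3^s/(k\binom{k-1}{s})$ for
integral $s$. It is at most $1/k$ for $s=0$ and for $s=2c-1$, because
$k-1\geq3(2c-1)$. Hence $|\sum_i\binom{\beta_i}{k}|\leq c/k<1$.

Since $2k\leq 14c$, a linear embedding $\pr^k\to\pr^{N+c}$ is homotopic to a
continuous map into $M$. The pullback of $B$ to $\pr^k$ has Chern character
\[
\sum_ie^{\beta_i\psi}=\sum_{j=0}^k\sum_i\binom{\beta_i}{j}(e^\psi-1)^j.
\]
The classes $(e^\psi-1)^j$ form a $\Z$-basis of the image of topological
$K$-theory. So $\sum_i\binom{\beta_i}{k}$ is an integer, hence zero.

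This holds for $c$ consecutive values of $k$. It follows that
$\sum_i\binom{\beta_i}{6c-2}g(\beta_i)=0$ for every polynomial $g$ of degree less
than $c$. By interpolation $\binom{\beta_i}{6c-2}=0$ for all $i$, so the $\beta_i$
are integers.
\end{proof}

\subsection{Lines and a Barth type theorem}

\begin{notation}\label{setup}
Let $X$ be an $n$-dimensional Fano manifold with $-K_X\sim rH$ and $|H|$ base
point free. Put $c:=n+1-r$, and assume that $c\geq1$ and $n\geq16c$. Choose
$n+1$ sections of $\sO(1)$ defining a finite morphism $\phi\colon X\to\pr^n$.
Their differentials give an exact sequence
\begin{equation}\label{normal}
0\to\sE\xrightarrow{\ \delta\ }\sO(1)^{\oplus n+1}\to\sN\to0,
\end{equation}
where $\sN$ is supported on the ramification divisor.
\end{notation}

By Kodaira vanishing, $H^i(\sO(j))=0$ for $0<i<n$ and all $j$, and
$H^n(\sO(j))=0$ for $j>-r$. Hence $\phi_*\sO_X$ is a sum of sheaves
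$\sO_{\pr^n}(-a)$ with $0\leq a\leq c$. So the ring $R$ is generated in degrees at
most $c$, and therefore
\begin{equation}\label{gg}
\sE^\vee(c)\text{ is globally generated.}
\end{equation}

A \emph{line} is an irreducible curve $\ell\subset X$ with $(H\cdot\ell)=1$. It is
mapped by $\phi$ isomorphically onto a line of $\pr^n$. We recall some standard
facts from \cite[II.1, II.3, IV.4, V.1]{Kol96}. Every point lies on a rational
curve of anticanonical degree at most $n+1<2r$, that is, on a line. Lines form a
projective family. We have $\rho(X)=1$ since $r>n/2+1$ \cite{Wis}, so any two
points are joined by a chain of lines.

Let $M_x$ be the scheme of lines through $x\in X$, and let $C_x\subset X$ be their
union. Each component of $M_x$ has dimension at least $r-2$. Since $M_x$ is finite
over the space $\pr^{n-1}$ of lines through $\phi(x)$, each component of $C_x$ has
codimension at most $c$. We write $\pi\colon U_x\to M_x$ for the universal line,
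and $\Sigma\subset U_x$ for the section contracted to $x$.

Let $X^\circ\subset X$ be a dense open set on which $\phi$ is \'etale and such
that every line meeting $X^\circ$ is free. Let $x\in X^\circ$. Then $M_x$ is smooth
of pure dimension
\[
N:=r-2=n-1-c\geq 15c-1.
\]
As $\phi$ is \'etale at $x$, the morphism $M_x\to\pr^{n-1}$ is injective and
unramified. So it is an embedding, and $M_x$ is connected since $2N\geq n-1$.
Thus $U_x=\pr(\sO\oplus\sO_{M_x}(1))$ is the blowing up of the cone over $M_x$ at
the vertex, and
\[
U_x\setminus\Sigma\simeq C_x\setminus\{x\},\qquad
\sO(1)|_{U_x}\simeq\pi^*\sO_{M_x}(1)\otimes\sO_{U_x}(\Sigma).
\]

\begin{lemma}\label{meet}
Let $Y\subset X$ be an irreducible closed subvariety with $\codim Y\leq n-2c$.
Then $C_x\cap Y\neq\emptyset$ for every $x\in X$.
\end{lemma}

\begin{proof}
First let $A\subset X$ be irreducible and closed with $\codim A\leq c$, and assume
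that some line meets both $A$ and $Y$. We show that $A\cap Y\neq\emptyset$.
If not, parametrize this line by $f\colon\pr^1\to X$ with $f(0)\in A$, $f(1)\in Y$
and $o:=f(\infty)\notin A\cup Y$. The morphisms which send $0$ into $A$, $1$ into
$Y$ and $\infty$ to $o$ form a scheme of dimension at least
\[
(n+r)-c-(n-2c)-n=1
\]
at $f$. Take a curve in this scheme and complete it in the family of lines. We get
a $\pr^1$-bundle over a smooth projective curve with three sections, mapped into
$A$, $Y$ and $\{o\}$. They are disjoint, so the bundle is a product with these as
constant sections. One constant section is contracted in $X$, hence all are. So
the family of morphisms is constant, which is absurd.

Now let $x$ and $x'$ lie on a line $\ell$, and assume that $C_{x'}$ meets $Y$.
A component $A$ of $C_x$ containing $\ell$ is joined to $Y$ by a line through $x'$,
so it meets $Y$. The assertion follows by induction along a chain of lines from
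$Y$ to $x$.
\end{proof}

\begin{proposition}\label{barth}
We have $H^j(X,\Q)=H\cdot H^{j-2}(X,\Q)$ for $0<j\leq n-2c$.
\end{proposition}

\begin{proof}
Let $\alpha\in H^j(X,\Q)$. By the Gysin sequence it is enough to show that $\alpha$
vanishes on $\hat X^\times$. Fix $x\in X^\circ$. By Lemma \ref{meet}, $C_x$ meets
every $C_y$, necessarily in dimension at least $n-2c$. Hence there are a smooth
projective variety $T$ with $\dim T\geq 2n-2c$ and morphisms $y,z\colon T\to X$
such that:
\begin{itemize}
\item $y$ is surjective, and $(y,z)$ is generically finite onto its image;
\item there are two families of lines over $T$, one joining $x$ to $z$ and the
other joining $z$ to $y$.
\end{itemize}
On either family, $\alpha$ pulls back to $\alpha_0+\alpha_1H$ with
$\alpha_0,\alpha_1\in H^*(T,\Q)$. Restricting to the marked sections, we see that
$z^*\alpha$ is a multiple of $z^*H$, and that $y^*\alpha-z^*\alpha$ is a multiple
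of $y^*H-z^*H$. So $y^*\alpha$ lies in the ideal $(y^*H,z^*H)$.

Let $\tilde Y$ be the total space of $z^*\sO(-1)$ over $T\times_{y,X}\hat X^\times$,
and let $\tilde Y_0$ be its zero section. Then $y^*\alpha$ vanishes on
$\tilde Y\setminus\tilde Y_0$. The natural morphism
$\tilde Y\to\hat X^\times\times\hat X$ is proper, and its Stein factorization
$\tilde Y\to Y$ is birational. The preimage $Y_0\subset Y$ of
$\hat X^\times\times\{0\}$ has dimension $n+1$, so $\codim Y_0>n-2c\geq j$. Its
preimage in $\tilde Y$ is $\tilde Y_0$.

By the decomposition theorem \cite{BBD}, the intersection cohomology $IH^*(Y)$ is
a direct summand of $H^*(\tilde Y)$, compatibly with the action of $H^*(Y)$ and
with restriction to open subsets of $Y$. This summand contains $1$. Hence it
contains $y^*\alpha$, which comes from $H^j(Y)$. The restriction
$IH^j(Y)\to IH^j(Y\setminus Y_0)$ is injective for $j\leq\codim Y_0$, by the
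cosupport condition. Therefore $y^*\alpha$ vanishes on $\tilde Y$, and so on
$\tilde Y_0$. Finally, $\tilde Y_0\to\hat X^\times$ is a projective surjection of
smooth varieties, so it is injective on rational cohomology.
\end{proof}

\subsection{The Hilbert function of $\sN$}

We keep Notation \ref{setup}. For $x\in X^\circ$ we put
$B_x:=\pi_*(\sN(-1)|_{U_x})$.

\begin{proposition}\label{numerics}
There are integers $1\leq\beta_1,\dots,\beta_c\leq 2c-1$ with the following
properties.
\begin{enumerate}
\item For $x\in X^\circ$, $B_x$ is a bundle of rank $c$ with roots
$\beta_1,\dots,\beta_c$, and $R\pi_*(\sN(j)|_{U_x})\simeq B_x(j+1)$ for all $j$.
\item Put $\nu_a:=\#\{i\mid\beta_i=a-1\}-\#\{i\mid\beta_i=a\}$. Then for all $j$,
\[
h^0(X,\sN(j))=\sum_{a=1}^{2c}\nu_a\,h^0(X,\sO(a+j)).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
(1) For a line $\ell$ through $x$, the bundle $\sE|_\ell$ is globally generated of
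degree $r$, and it is a subsheaf of $\sO(1)^{\oplus n+1}$. So
$\sE|_\ell\simeq\sO(1)^{\oplus r}\oplus\sO^{\oplus c}$. Put $A:=\pi_*(\sE(-1))$.
From \eqref{normal} we get $B_x=\sO^{\oplus n+1}/A$, which is a globally generated
bundle of rank $c$. The quotient of $\sE|_{U_x}$ by $\pi^*A\otimes\sO(1)$ is
trivial on the fibers of $\pi$ and restricts to $B_x$ on $\Sigma$. Hence we have
\begin{equation}\label{AB}
0\to\pi^*A\otimes\sO(1)\to\sE|_{U_x}\to\pi^*B_x\to0.
\end{equation}
The support of $\sN|_{U_x}$ is disjoint from $\Sigma$. So it is finite over $M_x$,
and $\sO(1)\simeq\pi^*\sO_{M_x}(1)$ near it. This gives the formula for $R\pi_*$.

Let $\sN'$ be the cokernel of $\sO(-1)^{\oplus n+1}\to\sE^\vee$. Then
$\pi_*\sN'=\pi_*\sE^\vee=B_x^\vee$, and in the same way
$\pi_*(\sN'(j))\simeq B_x^\vee(j)$. The sheaf $\sN'(c)$ is globally generated by
\eqref{gg}, and $\sN'|_\ell$ has length $c$. Forms of degree $c-1$ on $\ell$ give
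all functions on a subscheme of length at most $c$. Thus
$H^0(X,\sN'(2c-1))\to H^0(\ell,\sN'(2c-1))$ is onto, and $B_x^\vee(2c-1)$ is
globally generated. By Proposition \ref{integral}, the roots of $B_x$ are integers
in $[0,2c-1]$. They do not depend on $x$, as $X^\circ$ is connected.

The first order deformations of the map $\ell\to X$ fixing $x$ are the sections of
$T_X|_\ell$ vanishing at $x$. Hence \eqref{AB} identifies $\pi^*B_x$ with the
normal bundle of $C_x\setminus\{x\}$ in $X$. Let $M'\simeq M_x$ be the section of
$C_x$ by a hyperplane of $\pr^n$ missing $\phi(x)$. By Proposition \ref{barth},
$[C_x]$ is a positive multiple of $H^c$. The self-intersection formula gives
$c_c(B_x)=[C_x]|_{M'}\neq0$. So no root is zero.

(2) We first show that $H^0(\sN(j))=0$ for $j\leq-2c-1$. By \eqref{normal}, $\sN$
has no embedded points. So a nonzero section of $\sN(j)$ is nonzero at the generic
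point of a divisor. The universal family of lines meeting $X^\circ$ is smooth over
$X$, and its image meets every divisor. The pullback of $\sN$ to this family has
finite support and is flat over the smooth space of these lines. Hence the section
is nonzero on one of the lines, and $H^0(B_x(j+1))\neq0$ for some $x\in X^\circ$.
Since $B_x$ embeds in a sum of copies of $\sO_{M_x}(2c-1)$, we get $j\geq-2c$.
So both sides in (2) vanish for $j\leq-2c-1$.

Let $j>-r$. By Nakano vanishing for $T_X(j)=\Omega_X^{n-1}(r+j)$ and Kodaira
vanishing, $H^q(\sE(j))=0$ for $q\geq2$. Hence $H^q(\sN(j))=0$ for $q\geq1$.
It remains to show that the polynomial
\[
\Delta(j):=\chi(\sN(j))-\sum_a\nu_a\,\chi(\sO(a+j))
\]
is zero. It vanishes at the $n-3c$ integers $j$ with $-r<j\leq-2c-1$. By
\eqref{normal} and \eqref{AB},
\[
\ch(\sN)|_{M'}=(e^\psi-1)\ch(B_x)=\sum_a\nu_ae^{a\psi}.
\]
Since $6c\leq n-2c$ and $3c\leq N$, Proposition \ref{barth} shows that $\ch(\sN)$
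and $\sum_a\nu_ae^{aH}$ agree in $H^{2k}(X,\Q)$ for $k\leq3c$. By Riemann--Roch
$\deg\Delta<n-3c$, so $\Delta=0$.
\end{proof}

\section{Examples}\label{exsec}

\begin{example}\label{covers}
Let $f_1,\dots,f_e$ be general forms on $\pr^n$ with $\deg f_j=m_jw_j$ and
$m_j\geq2$. The variety
\[
X=(y_1^{m_1}=f_1,\dots,y_e^{m_e}=f_e)\subset\pr(1^{n+1},w_1,\dots,w_e)
\]
is smooth, $\sO(1)$ is globally generated, and $c=\sum w_j(m_j-1)$. If some
$w_j>1$, then $\sO(1)$ is not very ample. If all $w_j=1$ and all $m_j=2$, then $X$
has degree $2^c$. A union of general hypersurface sections of $X$ of total degree
less than $n+1-c$ is an snc Fano variety.
\end{example}

\begin{example}\label{sextic}
A general sextic in $\pr(1^n,2,3)$ is a Fano manifold of index $n-1$, and $|H|$
has a base point. Its section ring has a system of parameters of degrees
$1,\dots,1,2$. For $n\geq48$ it is covered by Corollary \ref{sop}.
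\end{example}

\begin{example}\label{grass}
For $m\geq5$ the Grassmannian $\operatorname{Gr}(2,m)$ has dimension $n=2m-4$ and
index $n/2+2$. Its Pl\"ucker ideal has height $\binom{m-2}{2}$ and needs
$\binom m4$ generators, so it is not a weighted complete intersection. Neither is
the spinor tenfold, which has index $8$. Log Fano manifolds of dimension $2r-1$
and index $r$ are not even bounded \cite[\S3.1]{F}.
\end{example}

\section{Theorems}\label{thmsec}

\subsection{Fano manifolds}

\begin{thm}[Main Theorem]\label{main}
Let $X$ be an $n$-dimensional Fano manifold with $-K_X\sim rH$ and $|H|$ base
point free. If $r\geq15n/16+1$, then $(X,H)$ is a weighted complete intersection.
\end{thm}

The inequality says that $n\geq16c$. The proof is given in Section \ref{proofsec}.

\begin{corollary}\label{sop}
Let $X$ be an $n$-dimensional Fano manifold with $-K_X\sim rH$ and $H$ ample.
Assume that there are sections $y_i\in H^0(\sO(a_i))$ with $a_i>0$
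$(0\leq i\leq n)$ which have no common zero, and that $\sum a_i-r\leq n/16$. Then
$(X,H)$ is a weighted complete intersection.
\end{corollary}

\begin{proof}
The ring $R=R(X)$ is Cohen--Macaulay, hence finite and free over $\C[y]$. Take
general forms $g_i(z_0,\dots,z_n)$ of degree $a_i$ and put
\[
R':=R[z_0,\dots,z_n]/(y_0-g_0,\dots,y_n-g_n).
\]
This ring is finite and free over both $R$ and $\C[z]$. By Bertini's theorem,
$\Spec R'$ is smooth where $z\neq0$, that is, outside the vertex. So $R'$ is a
normal domain, $X':=\Proj R'$ is smooth, $\sO_{X'}(1)$ is a globally generated
line bundle, and $R'=R(X')$. By adjunction
$\omega_{X'}\simeq\sO_{X'}(\sum a_i-r-n-1)$. Hence $R'$ is a complete intersection
by Theorem \ref{main}. This property descends along flat local homomorphisms
\cite{Av}, so $R$ is a complete intersection.
\end{proof}

\subsection{Log Fano manifolds and snc Fano varieties}

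\begin{thm}\label{logthm}
Let $(X,D)$ be an $n$-dimensional log Fano manifold, $n\geq1$, with
$-(K_X+D)\sim rL$ and $|L|$ base point free. If $r\geq15n/16+1$, then $X$ is a Fano
manifold with $\Pic(X)=\Z L$, and $(X,L)$ is a weighted complete intersection.
In particular, the components of $D$ are hypersurface sections.
\end{thm}

\begin{proof}
We have $r>n/2+1$. Hence $\rho(X)=1$, by \cite{Wis} if $D=0$ and by
\cite[Theorem 4.3]{F} if $D\neq0$. So $X$ is a Fano manifold. Its index is at most
$n+1<2r$, so $L$ generates $\Pic(X)$. Thus $-K_X\sim r'L$ with $r'\geq r$, and
Theorem \ref{main} applies.
\end{proof}

\begin{thm}\label{sncthm}
Let $\sX=X_0\cup\dots\cup X_k$, $k\geq1$, be an $n$-dimensional snc Fano variety
with $\omega_\sX^\vee\simeq L^{\otimes r}$ and $L$ globally generated. If
$r\geq15n/16+1$, then $(\sX,L)$ is a weighted complete intersection with
\[
R(\sX)\simeq\C[s_0,\dots,s_k,y_0,\dots,y_{n-k+e}]/(s_0\cdots s_k,\,G_1,\dots,G_e),
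\]
and $X_j=(s_j=0)$.
\end{thm}

\begin{proof}
Put $J:=\{0,\dots,k\}$ and $X_I:=\bigcap_{i\in I}X_i$ for
$\emptyset\neq I\subset J$. By \cite[Theorem 2.20]{F}, $\sX$ has a unique minimal
stratum. So each $X_I$ is nonempty and connected, and by adjunction it is a log
Fano manifold with boundary $\sum_{j\notin I}X_{I\cup\{j\}}$. A one-dimensional
$X_I$ with nonzero boundary would force $r=1$, so $\dim X_J\geq1$. Then
$n>\dim X_J\geq r-1\geq15n/16$, which gives $\dim X_J\geq15$. Theorem \ref{logthm}
applies to every $X_I$, and $H^1(X_I,L^{\otimes m})=0$ for all $m$.

For $j\notin I$, the divisor $X_{I\cup\{j\}}\subset X_I$ is defined by a section of
a power of $L$. We normalize this section by prescribing its restriction to
$X_{J\setminus\{j\}}$. These sections and the zero section on $X_j$ glue to a
homogeneous element $s_j\in R(\sX)$. We have $R(X_I)/(s_j)=R(X_{I\cup\{j\}})$.

Every homogeneous element of $R(X_J)$ extends to $\sX$. Indeed, by descending
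induction on $I$ it has been extended to the boundary of $X_I$, and then it lifts
to $X_I$ by the vanishing of $H^1$. Extend a homogeneous $\C$-basis of $R(X_J)$ in
this way. The $s_j$ with $j\notin I$ form a regular sequence in $R(X_I)$, so the
extensions form a basis of $R(X_I)$ over $\C[s_j\mid j\notin I]$. Gluing, we see
that they form a basis of $R(\sX)$ over $\C[s_0,\dots,s_k]/(s_0\cdots s_k)$.
Thus $R(\sX)$ is flat over this ring, and its fiber at the origin is the complete
intersection $R(X_J)$. Lifting the generators and the relations of $R(X_J)$ gives
the presentation.
\end{proof}

\begin{remark}
The singularities in \cite{Kol11} have a partial resolution whose exceptional set
is a Cartier divisor $\sX$ with conormal bundle $L$. If $(\sX,L)$ is as in Theorem
\ref{sncthm}, then the order of vanishing along $\sX$ filters the local ring with
associated graded ring $R(\sX)$. So in this range Koll\'ar's construction yields
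only complete intersection singularities.
\end{remark}

\section{Proof of Main Theorem \ref{main}}\label{proofsec}

If $c\leq0$, then $(X,\sO(1))\simeq(\pr^n,\sO_{\pr^n}(1))$ by \cite{KO}. So we may
use Notation \ref{setup}. Let $X'\supset X^\circ$ be the open set on which the map
$\delta$ in \eqref{normal} has rank at least $n$. The restriction of $\phi$ to any
prime divisor is generically unramified. Hence
\[
\codim(X\setminus X')\geq2.
\]
We call a line \emph{admissible} if it meets $X'$. Such a line need not be free.
We must control these lines too, in order to exclude poles along divisors.

\subsection{The inductive statement}

For a split bundle $F_0$ with a homomorphism $F_0\to\sN$, put
\[
\sT:=\ker\bigl(F_0\oplus\sO(1)^{\oplus n+1}\to\sN\bigr).
\]
This is a vector bundle, since there is an exact sequence
\begin{equation}\label{T}
0\to\sE\to\sT\to F_0\to0.
\end{equation}
A homomorphism $F_1\to F_0$ whose composite to $\sN$ vanishes induces $F_1\to\sT$,
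with zero component in $\sO(1)^{\oplus n+1}$.

\begin{proposition}\label{induction}
For $2\leq k\leq2c+1$ there is a complex $F_1\to F_0\to\sN$, where $F_0$ and $F_1$
are split bundles with summands of degree at least $k$, such that:
\begin{itemize}
\item[$(\mathrm a_k)$] the sequence
$0\to H^0(F_1(j))\to H^0(F_0(j))\to H^0(\sN(j))\to0$ is exact for all $j\leq-k$;
\item[$(\mathrm b_k)$] for every admissible line $\ell$, $F_1|_\ell$ maps
isomorphically onto the sum of the summands of degree at least $k$ of $\sT|_\ell$.
\end{itemize}
\end{proposition}

We use descending induction on $k$. For $k=2c+1$ we can take $F_0=F_1=0$, by
Proposition \ref{numerics} (2) and \eqref{gg}. Comparing Hilbert series with
Proposition \ref{numerics} (2), we see that $(\mathrm a_k)$ implies
\begin{equation}\label{mult}
(\text{multiplicity of }\sO(a)\text{ in }F_0)
-(\text{multiplicity of }\sO(a)\text{ in }F_1)=\nu_a
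\end{equation}
for all $a\geq k$.

Now let $1\leq k\leq2c$, and assume that we have a complex as in the proposition
for $k+1$. The case $k=1$ will be used in Section \ref{conclusion}. If $k\geq2$,
we add summands $\sO(k)$ to $F_0$ so that $H^0(F_0(-k))\to H^0(\sN(-k))$ becomes
surjective. The new $\sT$ contains the old one with quotient a sum of copies of
$\sO(k)$, so $(\mathrm a_{k+1})$ and $(\mathrm b_{k+1})$ still hold.

Let $X''$ be the open set on which $F_1$ is a subbundle of $\sT$, and put
\[
\sG:=(\sT/F_1)(-k)|_{X''}.
\]
Every admissible line $\ell$ lies in $X''$, and all summands of $\sG|_\ell$ have
degree at most zero. In other words,
\begin{equation}\label{unique}
\text{a section of }\sG|_\ell\text{ which vanishes at one point is zero.}
\end{equation}
In particular $X'\subset X''$. The complement of $X''$ misses $C_y$ for
$y\in X^\circ$, so it has codimension at least three by Lemma \ref{meet}.

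Suppose that $k=1$. We have $\sum_{a\geq1}\nu_a=0$ and $\sum_{a\geq1}a\nu_a=c$,
because all $\beta_i$ are positive. By \eqref{mult} for $a\geq2$, the bundle
$(\sT/F_1)|_\ell$ has rank $n+1-\nu_1$ and degree $r+c-\nu_1$. These numbers are
equal. Hence
\begin{equation}\label{trivial}
\text{if }k=1,\text{ then }\sG\text{ is trivial on every admissible line.}
\end{equation}

The heart of the proof is the following assertion.

\begin{claim}\label{key}
For every admissible line $\ell$, the restriction $H^0(X'',\sG)\to H^0(\ell,\sG)$
is bijective.
\end{claim}

\subsection{The obstruction bundle}\label{obstruction}

Let $\pi\colon U\to V$ be a family of admissible lines over a reduced base. Let
$w$ be a section of $\pi$, and let $v$ be a section of $w^*\sG$. By \eqref{unique},
the sheaf $R^1\pi_*\sG(-w)$ is locally free and commutes with base change. The
connecting homomorphism sends $v$ to a section $o(v)$ of this sheaf. It vanishes
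exactly at those lines along which $v$ extends to a section of $\sG$. Over the
zero locus the extensions are unique, and they form a section of $\sG$ on the
restricted family.

Assume that $k\geq2$. We have a homomorphism $\sG\to\sO(1-k)^{\oplus n+1}$, and it
kills every section of $\sG$ along a line. Suppose that it kills $v$. Suppose also
that $p$ of its components, $p\in\{n,n+1\}$, define a map
$\sG\to\sO(1-k)^{\oplus p}$ which is surjective at some point of each line of the
family. Then
\[
R^1\pi_*\sG(-w)\to R^1\pi_*\sO(1-k)(-w)^{\oplus p}
\]
is surjective. Its kernel $Q^{(p)}$ is a vector bundle, and $o(v)$ is a section of
$Q^{(p)}$. For lines through a fixed point of $X'$ we can take $p=n$. For lines
through a fixed point of $X^\circ$ we can take $p=n+1$.

\begin{lemma}\label{Q}
Let $k\geq2$, $y\in X^\circ$, and let $U\to V$ be the pullback of $U_y\to M_y$ by
a morphism $V\to M_y$. If $w$ is disjoint from $\Sigma$, then $Q^{(n+1)}$ is the
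pullback of a bundle on $M_y$ of rank $q:=\#\{i\mid\beta_i<k\}\leq c$ with top
Chern class
\[
\prod_{\beta_i<k}(\beta_i-k)\cdot\psi^q.
\]
For any family as above, $Q^{(n)}$ has rank $q+k-1\leq3c-1$.
\end{lemma}

\begin{proof}
Both $\sO_U(w)$ and $\sO(1)$ have degree one on the fibers and are trivial on
$\Sigma$, so they are isomorphic. Hence $Q^{(n+1)}$ is the pullback of the kernel
of $R^1\pi_*\sG(-1)\to R^1\pi_*\sO(-k)^{\oplus n+1}$ on $M_y$. By the definition
of $\sT$, the class of this kernel in the Grothendieck group is
\[
R\pi_*\bigl((\sN-F_0+F_1)(-k-1)\bigr).
\]
The first term is $B_y(-k)$. For $d\geq k$ we have
$R\pi_*\sO(d-k-1)=\bigoplus_{k\leq b<d}\sO_{M_y}(b-k)$. By \eqref{mult} for
$a\geq k+1$, the other two terms therefore subtract $\sO_{M_y}(b-k)$ exactly
$\sum_{a>b}\nu_a=\#\{i\mid\beta_i=b\}$ times, for each $b\geq k$. The remaining
Chern roots are the $(\beta_i-k)\psi$ with $\beta_i<k$.

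The rank of $Q^{(p)}$ is $-\chi(\sG(-1)|_\ell)-p(k-1)$, which does not depend on
the admissible line $\ell$. This gives the last assertion.
\end{proof}

\subsection{Proof of Claim \ref{key}}\mbox{}

\noindent\textbf{Injectivity.}
Suppose that $s\in H^0(X'',\sG)$ vanishes on $\ell$, and take $x\in\ell\cap X'$.
By \eqref{unique}, $s$ vanishes on $C_x$. For $y\in X^\circ$, some line through
$y$ meets $C_x$ by Lemma \ref{meet}. So $s(y)=0$, again by \eqref{unique}. Hence
$s=0$.

\smallskip
\noindent\textbf{Spreading out a section.}
Let $\sigma\in H^0(\ell,\sG)$. Choose $x\in\ell\cap X'$, with $x\in X^\circ$ if
$\ell$ meets $X^\circ$, and put $v:=\sigma(x)$. By \eqref{unique} it is enough to
find $s\in H^0(X'',\sG)$ with $s(x)=v$.

Consider the lines through $x$ along which $v$ extends. If $k\geq2$, they form the
zero locus of a section of $Q^{(n)}$ on $M_x$. If $k=1$, they are all lines
through $x$, by \eqref{trivial}. In both cases this locus has dimension at least
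$(r-2)-(3c-1)$ at $\ell$. Choose an irreducible closed subvariety of it which
contains $\ell$ and has exactly this dimension. Let $W\to X$ be the finite part of
the Stein factorization of the evaluation map of the corresponding family of
lines. Then $W$ is irreducible with
\[
\dim W=n+1-4c<n.
\]
The extensions of $v$ descend to a section of the pullback of $\sG$ to $W$, which
we again denote by $\sigma$.

\begin{claim}\label{reach}
Let $y\in X^\circ$ lie outside the image of $W$. Then there are a point $w\in W$
and a line through $y$ and the image of $w$ along which $\sigma(w)$ extends.
\end{claim}

\begin{proof}
By Lemma \ref{meet}, $W\times_XU_y$ is nonempty. For $k=1$ this suffices, by
\eqref{trivial}. Let $k\geq2$, and let $V$ be an irreducible component of
$W\times_XU_y$. Since $X$ is smooth,
\[
\dim V\geq\dim W-c\geq c.
\]
The variety $V$ is projective and finite over $U_y\setminus\Sigma$, which is affine
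over $M_y$. So $V$ is finite over $M_y$, and $\psi$ is ample on $V$. The family of
lines over $V$ has a tautological section $w$ disjoint from $\Sigma$. By Lemma
\ref{Q}, the top Chern class of $Q^{(n+1)}$ on $V$ is nonzero. Therefore the
section $o(\sigma(w))$ has a zero.
\end{proof}

\noindent\textbf{The case $x\in X^\circ$.}
Let $\Gamma$ be the variety of triples $(w,\ell',y)$, where $w\in W$, $y\in X'$,
and $\ell'$ is a line through $y$ and the image of $w$ along which $\sigma(w)$
extends. All lines through points of $X'$ are admissible. So the last condition is
closed by Section \ref{obstruction}, and $\Gamma$ is proper over $X'$. By Claim
\ref{reach}, some irreducible component $\Gamma_0$ maps onto $X'$.

Evaluating the extension at $y$ gives an $X'$-morphism from $\Gamma_0$ to the
total space of $\sG|_{X'}$. Its image is proper and affine over $X'$, hence finite.
Since $X'$ is normal, the trace of the tautological section on this image, divided
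by the degree, is a regular section $s$ of $\sG|_{X'}$. At each point, $s$ is a
weighted average of the values attained by $\Gamma_0$ over that point.

All values over $x$ are equal to $v$. Indeed, let $(w,\ell',x)\in\Gamma$. If $w$
maps to $x$, then $\sigma(w)=v$. Otherwise $\ell'$ is the only line joining $x$ to
the image of $w$, since $x\in X^\circ$. So $\ell'$ belongs to the family defining
$W$, and the extension of $\sigma(w)$ has value $v$ at $x$. Thus $s(x)=v$.
Finally, $s$ extends to $X''$ because $\codim(X\setminus X')\geq2$.

\smallskip
\noindent\textbf{The general case.}
By Claim \ref{reach}, some $\sigma(w)$ extends along a line which meets $X^\circ$.
By the previous case, this extension is the restriction of some
$s\in H^0(X'',\sG)$. Then $s-\sigma$ vanishes at $w$. By \eqref{unique} it
vanishes along a line through $x$ in the family defining $W$, and so $s(x)=v$.
This proves Claim \ref{key}. \qed

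\subsection{Conclusion}\label{conclusion}

Put $\Lambda:=H^0(X'',\sG)$. Since $\codim(X\setminus X'')\geq3$, we have
$H^1(X'',F_1(-k))=H^1(X,F_1(-k))=0$. Hence the sequence
\begin{equation}\label{lift}
0\to H^0(X,F_1(-k))\to H^0(X,\sT(-k))\to\Lambda\to0
\end{equation}
is exact. A splitting gives a homomorphism
\[
F_1^+:=F_1\oplus(\Lambda\otimes\sO(k))\to\sT.
\]
By $(\mathrm b_{k+1})$ and Claim \ref{key}, on every admissible line it is an
isomorphism onto the sum of the summands of degree at least $k$.

Let $k\geq2$. Then $F_1^+\to\sT$ has zero component in $\sO(1)^{\oplus n+1}$. So we
get a complex $F_1^+\to F_0\to\sN$ whose first map is injective, and it satisfies
$(\mathrm b_k)$. The kernel of the surjection $H^0(F_0(-k))\to H^0(\sN(-k))$ is
$H^0(\sT(-k))$, which equals $H^0(F_1^+(-k))$ by \eqref{lift}. Thus $(\mathrm a_k)$
holds as well. This proves Proposition \ref{induction}.

Finally let $k=1$. By \eqref{trivial}, $F_1^+\to\sT$ is an isomorphism on every
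admissible line. So it is an isomorphism on $X'$, and hence on $X$. Therefore
$\sT$ is a split bundle with summands of positive degree. The dual of \eqref{T} is
an exact sequence as in Proposition \ref{criterion}. Hence $(X,H)$ is a weighted
complete intersection, and Theorem \ref{main} is proved. \qed

\end{document}
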